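\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ac}{\mathcal{A}}
\newcommand{\dc}{\mathcal{D}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\nc}{\mathcal{N}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\pc}{\mathcal{P}}
\newcommand{\uc}{\mathcal{U}}
\newcommand{\vc}{\mathcal{V}}
\newcommand{\wc}{\mathcal{W}}
\newcommand{\opn}{\operatorname}
\newcommand{\Sp}{\opn{Sp}}
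\newcommand{\Or}{\opn{O}}
\newcommand{\SO}{\opn{SO}}

\title{On rational maps of small degree from\\ orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the rational maps of small degree from an orthogonal modular variety to an arbitrary variety.
Let $L$ be a primitive lattice of signature $(2,n)$ with $n\geq 3$ and let $\Gamma\subset \Or^+(L)$ have finite index.
Our main result is that every generically finite dominant rational map from $\dc_L/\Gamma$ of degree at most $c|\det L|^{\alpha}$ is birational to the quotient by a larger arithmetic group, where $c,\alpha>0$ depend only on $n$.
We deduce this by showing that every correspondence of such degree is a Hecke correspondence.
The result applies to moduli spaces of K3 surfaces, of deformation generalised Kummer varieties and of the other known hyperk\"ahler manifolds.
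As a corollary, if $d$ is an odd prime then the function field of the moduli space of K3 surfaces of degree $2d$ has no proper subfield containing $\CC$ of index at most $cd^{\alpha}$.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Let $L$ be a lattice of signature $(2,n)$ with $n\geq3$, let $\dc_L$ be its Hermitian symmetric domain and let $\fc_L(\Gamma)=\dc_L/\Gamma$ be the orthogonal modular variety defined by a finite index subgroup $\Gamma\subset\Or^+(L)$.
Moduli spaces of polarised K3 surfaces and of the known hyperk\"ahler manifolds are birational to such varieties.

Their birational geometry has mostly been studied through the Kodaira dimension.
General type results are due to Gritsenko, Hulek and Sankaran for K3 surfaces \cite{GHS1}, to Ma for large $n$ \cite{Ma} and to Dawes for deformation generalised Kummer fourfolds \cite{Dawes}; see also \cite{BBBF,HM}.
In the other direction, Agostini, Barros and Lai bounded the degree of irrationality of these moduli spaces from above by a polynomial in the degree of the polarisation \cite{ABL1,ABL2}.
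Behind both lines of work is the question of which algebraic constructions a modular variety admits, other than those supplied by its arithmetic.

The purpose of this paper is to show that, for finite maps and correspondences of degree below a power of the discriminant, there are none.
Our main result (Theorem \ref{mapthm}) is an analogue of L\"uroth's theorem for automorphic functions.
\begin{quote}
\emph{If $L$ is primitive, then every subfield $\CC\subset K\subset\CC(\fc_L(\Gamma))$ of index at most $c|\det L|^{\alpha}$ is the field of automorphic functions of an arithmetic group containing $\Gamma$.}
\end{quote}
Here $c,\alpha>0$ depend only on $n$.
Nothing is assumed about the variety with function field $K$, the extension need not be Galois, and $\Gamma$ may contain reflections or other torsion.
The result follows from Theorem \ref{corrthm}, which states that every correspondence of small degree from another orthogonal modular variety to $\fc_L(\Gamma)$ is a Hecke correspondence.
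For the moduli spaces studied in \cite{Dawes}, of generalised Kummer fourfolds with a split polarisation of degree $2d$, one has $n=4$ and $|\det L|=12d$, and we need no arithmetic condition on $d$.

Because the conclusion is exact, it can be iterated.
If the square-free integer $2d$ is large, we find that the function field of the moduli space of K3 surfaces of degree $2d$ cannot be reached from a rational function field by any tower, however long, of extensions of degree at most $cd^{\alpha}$ (Corollary \ref{hkcor}).
By \cite{ABL1,ABL2}, non-modular maps of polynomial degree do exist on these moduli spaces, so a power of the discriminant is the correct form for the bound.
We do not compute the exponent $\alpha$, and we do not expect our method to give the best one.

Clozel and Ullmo \cite{CU} and Mok and Ng \cite{MN} characterised Hecke correspondences by the assumption that they preserve the invariant metric or measure.
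We assume only a bound on the degree, in the spirit of the work of Lazarsfeld and Martin on very general curves and hypersurfaces \cite{LM}.
The difficulty is that a correspondence may be ramified, and may send divisors to the cusps, so that the rigidity theorems of Margulis and Mok do not apply to it.
We show that these defects are small.
We then use an algebraic form of Mok's argument on the characteristic bundle \cite{Mok}, which tolerates a small defect and still has an exact conclusion.

The first step draws on several earlier ideas.
Ramification is measured by intersections with the diagonal, as in the gonality estimates of Hwang and To \cite{HT} and of Bakker and Tsimerman \cite{BT}.
We use that inertia fixes few sheets of a level cover, as Cadoret and Tamagawa did for curves \cite{CT}.
We also construct auxiliary divisors on level covers and induct over subvarieties, as was done for integral points in \cite{ELV,BM}.

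\subsection{Structure of the paper}
In \S\ref{defsec}, we fix notation and study the conformal structure of an orthogonal modular variety.
In \S\ref{kssec}, we construct a Kuga--Satake map whose image has large degree.
In \S\ref{orbitsec}, we prove an estimate for monodromy orbits modulo a prime.
In \S\ref{countsec}, we use it to bound the number of cusps and coincidences on curves.
In \S\ref{confsec}, we show that correspondences of small degree preserve the conformal structure.
The main results and their applications to moduli spaces are given in \S\ref{mainsec}.

\section{Orthogonal modular varieties}\label{defsec}
Throughout, we fix $n\geq3$ and put $N=n+2$.
The letter $\kappa$ denotes a positive constant depending only on $n$, whose value may change from one occurrence to the next.
Varieties are complex and irreducible.

\subsection{Modular maps and Hecke correspondences}
A \emph{lattice} is a free $\ZZ$-module of finite rank with a non-degenerate integral symmetric bilinear form.
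It is \emph{primitive} if the values of the form generate $\ZZ$.
Any lattice becomes primitive after rescaling its form, which changes neither its domain nor its orthogonal group.

For $L$ of signature $(2,n)$, the domain $\dc_L$ is one component of
\[
\{[x]\in\PP(L\otimes\CC)\mid (x,x)=0,\ (x,\overline x)>0\},
\]
and $\Or^+(L)$ is its stabiliser in $\Or(L)$.
A \emph{rational similarity} $\dc_M\to\dc_L$ is a map induced by a linear isomorphism $M\otimes\QQ\to L\otimes\QQ$ that multiplies the form by a constant.
The rational similarities of $\dc_L$ form a countable group.
A subgroup is \emph{arithmetic} if it is commensurable with the image of $\Or^+(L)$.
We often identify a subgroup of $\Or^+(L)$ with its image.

\begin{defn}
A rational map $\fc_L(\Gamma)\dashrightarrow Y$ is \textbf{modular} if, for some arithmetic group $\Gamma'\supset\Gamma$, it is the projection to $\fc_L(\Gamma')$ followed by a birational map.

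A \textbf{correspondence of degree $k$} from $\fc_M(\Gamma_M)$ to $\fc_L(\Gamma)$ is a closed subvariety of their product that dominates both factors and is generically finite of degree $k$ over the first.
It is a \textbf{Hecke correspondence} if it is the image of the graph of a rational similarity $\dc_M\to\dc_L$.
\end{defn}

\subsection{The conformal structure}\label{conformalsub}
Let $B=\fc_M(\Gamma_M)$, where $M$ has signature $(2,m)$ with $m\geq3$ and $\Gamma_M$ is neat.
Let $\overline B$ be a smooth projective toroidal compactification with simple normal crossing boundary $\partial B$ \cite{AMRT}.
Let $\vc$ be the canonical extension of the flat bundle defined by $M$, let $\lc_B\subset\vc$ be the tautological line bundle and let $\wc=\lc_B^{\perp}/\lc_B$.
By \cite{Mumford}, we have $\Omega^1_{\overline B}(\log\partial B)=\lc_B\otimes\wc$.
The quadratic form on $\wc$ therefore defines an everywhere non-degenerate tensor
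\[
q_B\in H^0\big(\overline B,\opn{Sym}^2\Omega^1_{\overline B}(\log\partial B)\otimes\lc_B^{-2}\big).
\]
The bundle $\lc_B$ is the pull-back of an ample line bundle on the Baily--Borel compactification, whose boundary has dimension at most $1$.
In particular, $\lc_B^{m-1}\cdot Z=0$ for each component $Z$ of $\partial B$.

Let $p:Q\to\overline B$ be the bundle of isotropic lines in the logarithmic tangent bundle.
It is a smooth projective variety of dimension $2m-2$.
Let $\xi$ be the class of the dual of its tautological line bundle.
The next lemma is the intersection-theoretic form of the degeneracy exploited by Mok in \cite{Mok}.

\begin{lemma}\label{moklemma}
The class $\xi$ is nef and $\xi^{2m-2}=0$.
There is a constant $c_m>0$ such that $\xi^{2m-3}\cdot p^*Z=c_m\,\lc_B^{m-1}\cdot Z$ for every divisor $Z$ on $\overline B$.
\end{lemma}
\begin{proof}
The bundle $\lc_B\otimes\wc$ is the smallest non-zero step of the Hodge filtration of $\wedge^2\vc$, so it is nef by semipositivity \cite{Kawamata}.
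Hence $\xi$ is nef.

Put $\ell=c_1(\lc_B)$.
The residues of $\vc$ are nilpotent, so its rational Chern classes vanish \cite[Appendix B]{EV}, and the total Segre class of $\wc$ is $c(\wc)^{-1}=1-\ell^2$.
If $\zeta$ is the hyperplane class of $\PP(\wc)$, then $Q\subset\PP(\wc)$ has class $2\zeta$ and $\xi=\zeta+\ell$.
Therefore
\[
p_*\xi^j=2\left(\binom{j}{m-2}-\binom{j}{m}\right)\ell^{\,j-m+2}.
\]
The coefficient is zero for $j=2m-2$ and positive for $j=2m-3$.
\end{proof}

\section{Kuga--Satake maps}\label{kssec}
Let $L$ be a primitive lattice of signature $(2,n)$ and let $\nu$ be the number of primes dividing $2\det L$.
Put $V=L\otimes\QQ$ and $G=\opn{Spin}(V)$, and let $\rho:G\to\SO(V)$ be the double cover.
As $N\geq5$, the group $G$ is absolutely almost simple.

The group $G$ acts faithfully on the even Clifford algebra $C^+(V)$ by left multiplication.
Each point of $\dc_L$ defines a homomorphism $\opn{U}(1)\to G(\RR)$, and so a Hodge structure of weight one on $C^+(V)$.
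These are all polarised by one $G$-invariant symplectic form \cite{DeligneK3}.
If $\oc\subset C^+(V)$ is a $\ZZ$-lattice of full rank then, by Zarhin's trick \cite{Zarhin},
\[
H=(\oc\oplus\oc^{\vee})^{\oplus4}
\]
carries a $G$-invariant principal polarisation.
Let $\Sp(H)[3]$ be the principal congruence subgroup of level $3$, which is neat, and let $\ac$ be the corresponding Siegel modular variety.
Up to isomorphism, $\ac$ depends only on $n$.
We put
\[
\Gamma_H=G(\QQ)\cap\Sp(H)[3],\qquad X=\dc_L/\Gamma_H ,
\]
and obtain a finite unramified morphism $X\to\ac$.
Let $\lambda$ be the Hodge line bundle of $\ac$ and put $\deg X=\int_X c_1(\lambda)^n$.
On $\dc_L$, the Chern form of $\lambda$ is a multiple of that of $\lc_X$ by a constant depending only on $n$.

\subsection{The choice of lattice}
\begin{proposition}\label{volprop}
One can choose $\oc$ so that
\[
|\Or^+(L):\Or^+(L)\cap\rho(\Gamma_H)|\leq\kappa^{\nu}
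\qquad\text{and}\qquad
\deg X\geq\kappa^{-\nu}\,|\det L|^{1/(2N^2)}.
\]
\end{proposition}
\begin{proof}
We write $\kappa_p$ for a constant which equals $1$ for odd $p$, and is of type $\kappa$ for $p=2$.

\smallskip\noindent\textbf{Local groups.}
For each prime $p$, choose a sublattice $L'_p\subset L\otimes\ZZ_p$ with an orthogonal basis $v_1,\ldots,v_N$.
For odd $p$ we take $L'_p=L\otimes\ZZ_p$.
For $p=2$ we take a sublattice of index $2$ in each indecomposable binary block of a Jordan splitting.
Let $a_1\leq\cdots\leq a_N$ be the valuations of the numbers $(v_i,v_i)$.
Choose $l$ with $a_{l+1}-a_l$ maximal and put $\theta_p=p^{-(a_{l+1}-a_l)/2}$.
As $L$ is primitive, $a_1=0$ for odd $p$ and $a_1\leq1$ for $p=2$.
As $\opn{ord}_p(\det L)\leq Na_N$, we obtain
\begin{equation}\label{thetaprod}
\prod_p\theta_p\leq2\,|\det L|^{-1/(2N^2)}.
\end{equation}

Let $e_i=v_i/\sqrt{(v_i,v_i)}\in V\otimes\overline\QQ_p$.
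We write $\|\cdot\|$ for the largest $p$-adic absolute value of a coefficient in this orthonormal basis, both for matrices and for elements of the Clifford algebra.
If $g\in\SO(L'_p)$ then the integrality of $g$ and of $g^{-1}={}^tg$ gives $|g_{ij}|\leq p^{-|a_i-a_j|/2}$.
Let $\sigma$ be the diagonal matrix with $l$ entries $-1$ followed by $N-l$ entries $1$.
Then $\|g\|\leq1$ and $\|g\sigma-\sigma g\|\leq\theta_p$.

The element $\epsilon=e_1\cdots e_l$ acts on $V\otimes\overline\QQ_p$ by conjugation as $\pm\sigma$.
Let $K^0_p\subset G(\QQ_p)$ be the preimage of $\SO(L'_p)$, let $\gamma\in K_p^0$ and put $z=\gamma\epsilon\gamma^{-1}\epsilon^{-1}$.
Then $\|\rho(z)-1\|\leq\theta_p$.
For the standard form, $\opn{Spin}_N\to\SO_N$ is finite \'etale over $\ZZ[1/2]$ with kernel $\{\pm1\}$.
Finiteness gives $\|\gamma\|\leq\kappa_p$.
The ideal of the kernel is the product of the ideals of $1$ and $-1$, which gives $\|z-1\|\,\|z+1\|\leq\kappa_p\theta_p$.
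One of these two factors is at least $|2|_p$, so $\|z-\chi(\gamma)\|\leq\kappa_p\theta_p$ for some sign $\chi(\gamma)$.

If $\theta_p<1/\kappa_p$ for a large enough $\kappa_p$, this sign is unique and multiplicative in $\gamma$, and we put $K_p=\ker\chi$.
Otherwise we put $K_p=K_p^0$.
In either case, all $\gamma\in K_p$ satisfy
\begin{equation}\label{lincond}
\|\gamma\|\leq\kappa_p,\qquad\|\gamma\epsilon-\epsilon\gamma\|\leq\kappa_p\theta_p .
\end{equation}

\smallskip\noindent\textbf{The index.}
Let $\Gamma_1=G(\QQ)\cap\prod_pK_p$ and let $\oc\subset C^+(V)$ be its $\ZZ$-span.
This is an order of full rank, because $\Gamma_1$ is arithmetic and Zariski dense in $G$, and $G$ spans $C^+(V)$.
The spinor norms of elements of $\SO(L)$ are units, up to squares, at the primes not dividing $2\det L$, so they take at most $2^{\nu+1}$ values.
The stabiliser of $L'_2$ has bounded index, and $K_p\neq K^0_p$ for at most $\nu$ primes.
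Hence $\Or^+(L)\cap\rho(\Gamma_1)$ has index at most $\kappa^{\nu}$ in $\Or^+(L)$.
As $\Gamma_1$ preserves $H$, the first inequality follows.

\smallskip\noindent\textbf{The volume.}
Let $\omega$ be the invariant top form on $\SO(V)$ given on the Lie algebra by $\bigwedge_{i<j}d\Xi_{ij}$ in an orthonormal basis.
Up to sign it does not depend on the basis, and its square is defined over $\QQ$.
Its pull-back therefore defines the Tamagawa measure of $G$, and its real component depends only on $n$.
Let $\widehat K_p\subset G(\QQ_p)$ be the stabiliser of $\oc\otimes\ZZ_p$.
Then $\Gamma_H\subset\prod_p\widehat K_p$.
As $G$ has strong approximation and Tamagawa number $1$ \cite{Weil}, we have
\[
\deg X\geq\kappa^{-1}\prod_p\opn{vol}(\widehat K_p)^{-1}.
\]
The conditions \eqref{lincond} pass to $\ZZ_p$-linear combinations, so they hold on $\widehat K_p\subset\oc\otimes\ZZ_p$.
If $p\nmid2\det L$, then $\widehat K_p\subset\opn{Spin}(L\otimes\ZZ_p)$, whose volume is $p^{-\dim G}|\opn{Spin}(L\otimes\FF_p)|\leq1$.
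By \eqref{thetaprod}, it remains to show that $\opn{vol}(\widehat K_p)\leq\kappa\theta_p$ for the other primes.

Each $g\in\rho(\widehat K_p)$ satisfies $\|g\|\leq\kappa$ and $\|g\sigma-\sigma g\|\leq\kappa\theta_p$.
Summing over the diagonal sign matrices $w$ gives $\sum_w\det(1+wg)=2^N$, so $|\det(1+wg)|_p\geq|2^N|_p$ for some $w$.
The Cayley transform $\Xi=(1-wg)(1+wg)^{-1}$ then satisfies $\|\Xi\|\leq\kappa$ and $|\Xi_{1N}|\leq\kappa\theta_p$.
In these coordinates, $\omega$ has density $\det(1+\Xi)^{1-N}$ up to a power of $2$, and this is bounded because $\det(1+\Xi)\det(1+wg)=2^N$.
Each $\Xi_{ij}$ ranges over a $\QQ_p$-line in $\overline\QQ_p$, on which the set $|\Xi_{ij}|\leq x$ has measure at most $x$.
The required bound follows.
\end{proof}

\noindent\textbf{Assumption:} from now on, $H$ and $X$ are as in Proposition \ref{volprop}.

\subsection{Invariant tensors}
Put $R=\bigoplus_{j\leq j_0}\opn{End}(H)^{\otimes j}$ and let $R^G\subset R$ be the saturated sublattice of $G$-invariants.
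As $G$ is reductive and contains $-1$, it is the pointwise stabiliser of $R^G$ in $\Sp(H_\QQ)$ when $j_0$ is large \cite[Proposition 3.1]{DeligneHC}.
We may take $j_0$ to depend only on $n$, since the same is true of the complex representation $H_\CC$.
The elements of $R^G$ are Hodge classes at a point of the Siegel space exactly when its homomorphism from $\opn{U}(1)$ factors through $G(\RR)$.
The domain $\dc_L$ is a connected component of this locus.

\begin{lemma}\label{grouplemma}
\begin{enumerate}[(i)]
\item The centraliser of $G$ in $\Sp(H_\RR)$ is compact.
\item An element of $\Sp(H)[3]$ that normalises $G$ belongs to $G$.
\item The morphism $X\to\ac$ is birational onto its image.
\end{enumerate}
\end{lemma}
\begin{proof}
The centraliser commutes with a Weil operator, which gives (i).
An element as in (ii) acts on $R^G$, where the polarisation is definite.
It therefore acts with finite order and trivially modulo $3$, so it acts trivially.
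For (iii), a very general $z\in\dc_L$ has Hodge group $G$.
If $\gamma\in\Sp(H)[3]$ and $\gamma z\in\dc_L$, then $\gamma G\gamma^{-1}\subset G$, and so $\gamma\in\Gamma_H$ by (ii).
\end{proof}

\section{Monodromy orbits modulo a prime}\label{orbitsec}
We begin with a finite version of an argument of Furstenberg \cite{Furstenberg}.

\begin{lemma}\label{furstlemma}
Suppose a group acts linearly on an $\FF_q$-vector space of dimension at most $\kappa$ and preserves a probability measure $\mu$.
Let $0<\eta\leq1/2$.
Then every subspace $U_0$ with $\mu(U_0)\geq\eta$ contains a subspace $U$ which has positive measure and at most $\eta^{-\kappa}$ translates.
\end{lemma}
\begin{proof}
Put $\eta_0=\eta$ and $\eta_{j+1}=\eta_j^2/5$.
Suppose that $\mu(U_j)\geq\eta_j$ and that $U_j$ has at least $s=\lceil2/\eta_j\rceil$ translates.
By inclusion--exclusion, two of them meet in a set of measure at least $1/\binom s2\geq\eta_{j+1}$.
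Translating back, we obtain $U_{j+1}\subsetneq U_j$ with $\mu(U_{j+1})\geq\eta_{j+1}$.
This process stops after at most $\kappa$ steps.
\end{proof}

Fix a basis $r=(r_1,\ldots,r_s)$ of $R^G$.
For a subgroup $\Pi\subset\Sp(H)[3]\times\Sp(H)[3]$, we write $\Pi_1$ for its first projection and $\Omega_q$ for the $\Pi$-orbit of $(r,r)$ in $(R/qR)^s\times(R/qR)^s$.

\begin{proposition}\label{orbitprop}
Let $\varphi\in\Sp(H)$, viewed as a map from the first copy of $H$ to the second.
Let $\beta\geq2$ and $0<\eta\leq1/2$.
Assume that
\begin{enumerate}[(i)]
\item in some bases of the two copies of $H$, both $\varphi$ and a set of generators of $\Pi$ have entries of absolute value at most $e^{\beta}$;
\item $\Pi_1$ acts semisimply on $H_\QQ$, its Zariski closure contains $G$, and it does not normalise $G$;
\item $\varphi\gamma_1\neq\gamma_2\varphi$ for some $(\gamma_1,\gamma_2)\in\Pi$.
\end{enumerate}
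Then, for all but $(\beta/\eta)^{\kappa}$ primes $q$, fewer than $\eta|\Omega_q|$ of the pairs $(x,y)\in\Omega_q$ satisfy $y=\varphi x$.
\end{proposition}
\begin{proof}
Let
\[
R'=\{x\in R_\QQ\mid\varphi\gamma_1x=\gamma_2\varphi x\text{ for all }\gamma\in\Pi\}.
\]
This subspace is stable under $\Pi_1$.
We first show that
\begin{equation}\label{notcontained}
R^G\not\subset R'.
\end{equation}
Otherwise, each element $\gamma_1^{-1}\varphi^{-1}\gamma_2\varphi$ fixes every $\Pi_1$-translate of $R^G$ pointwise, so it lies in the intersection of the $\Pi_1$-conjugates of $G$.
By (ii), this intersection is a proper normal algebraic subgroup of $G$, so it is finite.
As $\Sp(H)[3]$ is torsion-free, $\gamma_1^{-1}\varphi^{-1}\gamma_2\varphi=1$, which contradicts (iii).

Choose at most $\kappa$ elements $\gamma^{(i)}\in\Pi$ that span the image of $\QQ[\Pi]$ in $\opn{End}(R_\QQ\oplus R_\QQ)$.
We may take them to be words of bounded length in the generators, so their entries are at most $e^{\kappa\beta}$.
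Let $J=\eta^{-\kappa}$ be the bound of Lemma \ref{furstlemma}.
We exclude three sets of primes.
\begin{enumerate}[(a)]
\item The space $R'$ is the kernel of the map $\Phi=(\varphi\gamma_1^{(i)}-\gamma_2^{(i)}\varphi)_i$.
We exclude the primes modulo which the rank of $\Phi$ drops.
\item By semisimplicity, there is an endomorphism $P$ of $R_\QQ$ that commutes with the $\gamma^{(i)}_1$, kills $R'$ and satisfies $\Phi(1-P)=0$.
It is a $\Pi_1$-equivariant projector with kernel $R'$.
The conditions on $P$ are linear, so by Cramer's rule we may choose it with denominator at most $e^{\kappa\beta}$.
We exclude the primes dividing this denominator.
\item The eigenvalues of $\gamma^{(i)}$ are algebraic units congruent to $1$ modulo $3$, so no ratio of two distinct eigenvalues is a root of unity.
Hence, for each $a\geq1$, the operator $\gamma^{(i)}$ is a polynomial in $(\gamma^{(i)})^a$ with rational coefficients.
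We may choose these with common denominator at most $e^{\kappa a\beta}$.
We exclude the primes dividing these denominators for $a\leq J$.
\end{enumerate}
In total, at most $\kappa J^2\beta$ primes are excluded.

Suppose the conclusion fails for some other prime $q$.
Apply Lemma \ref{furstlemma} to the uniform measure on $\Omega_q$, with $U_0$ the graph of $\varphi$.
The resulting subspace $U$ is stable under some power $(\gamma^{(i)})^a$ with $a\leq J$.
By (c), it is stable under each $\gamma^{(i)}$.
If $(x,\varphi x)\in U\cap\Omega_q$, it follows that $\Phi x=0$.
By (a) and (b) we have $Px=0$, and so $Pr\equiv0\bmod q$ by equivariance.

As $P$ commutes with $G$, it restricts to an idempotent endomorphism of $R^G\otimes\ZZ_{(q)}$.
As $R^G$ is saturated, this restriction vanishes modulo $q$, so it is zero.
This contradicts \eqref{notcontained}.
\end{proof}

\section{Cusps and coincidences}\label{countsec}
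Let $C$ be a smooth projective curve and let $x:C\dashrightarrow X$ be a rational map.
We put $\deg x=\int_Cx^*c_1(\lambda)$.
A \emph{cusp} of $x$ is a point of $C$ at which $x$ does not extend to a morphism to $X$.
A \emph{coincidence} of a pair $(x_1,x_2)$ is a point at which both maps are defined and take the same value.
In this section we show that, if $\deg X$ is large, then cusps and coincidences are rare on sufficiently general curves.

\subsection{The ambient variety}
Everything in this subsection depends only on $n$ and on an integer $t\geq2$.
Fix a smooth projective toroidal compactification $\overline\ac$ of $\ac$ with simple normal crossing boundary $\sum\partial_i$.
The bundle $\lambda$ extends to a nef line bundle on $\overline\ac$, which computes the integrals $\deg X$ and $\deg x$ \cite{Mumford}.
Let $\hc_1,\hc_2$ and $\lambda_1,\lambda_2$ be the pull-backs to the square of the standard local system and of $\lambda$.
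Let $\uc\subset\ac\times\ac$ be the complement of the diagonal.

Blow up $\overline\ac\times\overline\ac$ along the product of the ideals of the subvarieties $\partial_i\times\partial_i$.
Then blow up the strict transform of the diagonal, and the pull-backs of the ideals of the strata $(\bigcap_{i\in I}\partial_i)\times\overline\ac$ for non-empty $I$.
We obtain a projective compactification $\pc$ of $\uc$, on which these last centres become Cartier divisors $E_0$ and $E_I$.
Fix a very ample class $A$ on $\pc$ such that $A-E_0$, the $A-E_I$, $A-\sum_iE_{\{i\}}$ and $A-\lambda_1$ are globally generated.
Degrees of subvarieties of $\pc$ are taken with respect to $A$.

The map from $\pc$ to the square of the Baily--Borel compactification of $\ac$ is an isomorphism over $\uc$, and $\lambda_1+\lambda_2$ is ample on the target.
So $\kappa(\lambda_1+\lambda_2)-A$ has no base points in $\uc$ for a suitable integer $\kappa$.
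For every curve $C\to\pc$ meeting $\uc$, we therefore have
\begin{equation}\label{Acompare}
A\cdot C\leq\kappa\,(\lambda_1+\lambda_2)\cdot C .
\end{equation}

By a \emph{test pair} $(E,\varphi)$ we mean one of the following divisors, together with a flat symplectic isomorphism defined on the part of $\uc$ near each point of that divisor.
\begin{enumerate}
\item $E=E_0$, and $\varphi:\hc_1\to\hc_2$ is the flat extension of the identity on the diagonal.
This also makes sense near the boundary.
Indeed, if $z_i,z_i'$ are corresponding boundary coordinates on the two factors, then $z_i'/z_i$ is close to $1$ near $E_0$.
So the segment from $z$ to $z'$ stays in $\ac$, and $\varphi$ is parallel transport along it.
\item $E=E_I$, and $\varphi=\prod_{i\in I}T_i^{a_i}:\hc_1\to\hc_1$.
Here $T_i$ is the monodromy around $\partial_i$, and the $a_i$ are positive integers with $\sum a_i\leq t$.
This automorphism is flat because the local monodromy groups are abelian.
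It is unipotent, and it is non-trivial because the logarithms of the $T_i$ are linearly independent.
\end{enumerate}
There are at most $t^{\kappa}$ test pairs.
We fix finite covers of $E_0$ and of the $E_I$ by open semi-algebraic sets $\nc\subset\pc$, such that the map in (1), respectively each $T_i$ in (2), is defined on $\nc\cap\uc$.
These covers, like $\pc$ and $A$, do not depend on $t$.

\subsection{Subvarieties of bounded degree}
Let $W\subset\pc$ be a closed subvariety meeting $\uc$, of dimension $d\geq1$ and of degree at most $\Delta$, where $\Delta\geq2$.
Choose a finite linear projection $W\to\PP^d$ that factors through a birational projection onto a hypersurface in $\PP^{d+1}$.
The projection is \'etale wherever the last partial derivative of the equation of this hypersurface is non-zero.
Multiply that derivative by a form of bounded degree that vanishes on $\pc\setminus\uc$ but not on $W$.
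Let $W^\circ\subset W$ be the open set where the product is non-zero.
Then $W^\circ\subset\uc$, the variety $W^\circ$ is \'etale over $\PP^d$, and $W\setminus W^\circ$ has degree at most $\kappa\Delta^2$.

\begin{lemma}\label{complexitylemma}
Let $w_0\in W^\circ$.
One can choose bases of the fibres of $\hc_1,\hc_2$ at $w_0$, and a path in $W^\circ$ from $w_0$ to each point $w$, with the following properties.
\begin{enumerate}[(i)]
\item The monodromy group of $\hc_1\oplus\hc_2$ on $W^\circ$ is generated by matrices with entries at most $\exp(\Delta^{\kappa})$.
\item The maps $\varphi$ of all test pairs, at all points $w\in\nc\cap W^\circ$, are transported by these paths to at most $(\Delta t)^{\kappa}$ matrices, with entries at most $\exp((\Delta t)^{\kappa})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Using a semi-algebraic triangulation, fix a finite cover of $\uc$ by simply connected open semi-algebraic sets $U_j$, and fix frames of $\hc_1,\hc_2$ on each.
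Semi-algebraic sets have finitely many connected components.
So the transition matrices lie in a finite set independent of $W$, as do the matrices of the $T_i$ and of the map in (1) on the sets $\nc\cap U_j$.

The variety $W$ is cut out set-theoretically by a bounded number of equations of degree at most $\Delta$, and $W^\circ$ by one further inequation of degree at most $\kappa\Delta$.
By the Oleinik--Petrovsky--Thom--Milnor bound \cite[Chapter 7]{BPR}, the sets $W^\circ\cap U_j$ have at most $\Delta^{\kappa}$ connected components in total.
Form the connected graph whose vertices are these components, with an edge for each component of a pairwise intersection.
Choose a spanning tree, and use it to choose the paths.
Transport along the tree is a product of at most $\Delta^{\kappa}$ transition matrices, and depends only on the final vertex.
The remaining edges give generators of the monodromy group.
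Both claims follow.
\end{proof}

\begin{lemma}\label{divisorlemma}
Let $\pi:Y\to W$ be a finite surjective morphism of degree $\mu$ from a normal variety, \'etale over $W^\circ$.
Let $E$ be $E_0$ or one of the $E_I$.
Let $E'$ be the part of $\pi^*E$ supported on some of its connected components, and suppose that $\pi_*E'\leq\eta\mu\,E|_W$ as cycles.
Let $\tau$ be a positive integer with $d\tau(1+\tau)^{d-1}\eta<1$.
Then there is an effective divisor $Z$ on $Y$, whose image in $W$ has degree at most $\kappa\mu\Delta^3$, such that
\[
\tau\,E'\cdot C\leq2\,A\cdot C
\]
for every curve $C\to Y$ whose image is not contained in $Z$.
\end{lemma}
\begin{proof}
We omit pull-backs from the notation.
The divisor $E'$ is Cartier and $\oc(E')|_{E'}=\oc(E)|_{E'}$.
Put $A'=A+\tau(A-E)$, which is ample.
For $0\leq j<\tau l$, the class $lA'-(lA-jE)$ is globally generated.
Hence
\[
h^0(Y,lA-\tau lE')\geq h^0(Y,lA)-\sum_{j<\tau l}h^0(E',lA-jE)\geq h^0(Y,lA)-\tau l\,h^0(E',lA').
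\]
As $A-E$ is nef and $E|_W$ is effective,
\[
(A')^{d-1}\cdot E'\leq\eta\mu\,(A')^{d-1}\cdot A\cdot W\leq\eta\mu(1+\tau)^{d-1}\deg W .
\]
By asymptotic Riemann--Roch and the assumption on $\tau$, the class $A-\tau E'$ is big.

To bound the degree of $Z$, we need a section of a controlled multiple.
The finite map $Y\to\PP^d$ is \'etale outside a hypersurface of degree at most $b=\kappa\Delta^2$, where we take $b$ to be an integer.
So $(b-d-1)A-K_Y$ is linearly equivalent to an effective Weil divisor.

Put $D=b(A-\tau E')$.
On a resolution of $Y$, write $D$ as an ample plus an effective $\QQ$-divisor, and choose a general point $y$.
Add to the effective part $d$ times the average of many general members of $|A|$ through $y$.
The multiplier ideal of the sum has $y$ as an isolated zero.
By Nadel vanishing \cite[Theorem 9.4.8]{Lazarsfeld}, the class $K+D+(d+1)A$ has a section that does not vanish at $y$.

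Pushing forward to $Y$, we see that $D+bA=b(2A-\tau E')$ is represented by an effective divisor $Z$.
Its degree is at most $2b\mu\Delta$, and $Z\cdot C\geq0$ is the required inequality.
\end{proof}

\subsection{The induction}
Let $S\subset X\times X$ be a closed subvariety that dominates the first factor, and whose image in $\ac\times\ac$ meets $\uc$.
Let $\overline S\subset\pc$ be the closure of the part of this image lying in $\uc$.

\begin{lemma}\label{steplemma}
Let $W\supset\overline S$ be a closed subvariety of $\pc$ of degree at most $\Delta$, and suppose that $\deg X>\Delta$.
Then there is a closed subset $W'\subset W$ of pure codimension one and degree at most $(\Delta t)^{\kappa}$ with the following property.
If $(x_1,x_2):C\dashrightarrow S$ is a curve whose general point maps to $W\cap\uc\setminus W'$, then
\[
\#\{\text{cusps of }x_1\}+\#\{\text{coincidences of }(x_1,x_2)\}\leq\frac3t\,A\cdot C .
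\]
\end{lemma}
\begin{proof}
We include $W\setminus W^\circ$ in $W'$.
So we may assume that the preimage $S^\circ\subset S$ of $W^\circ$ is non-empty.
Choose a base point $w_0$ in its image.
By lifting to $\dc_L\times\dc_L$, identify both fibres at $w_0$ with $H$.
Let $\Pi\subset\Sp(H)[3]\times\Sp(H)[3]$ be the monodromy group of $W^\circ$.

\smallskip\noindent\textbf{The monodromy.}
We check condition (ii) of Proposition \ref{orbitprop}.
Semisimplicity is Deligne's theorem \cite[4.2.6]{DeligneII}.
As $S^\circ$ dominates $X$, the group $\Pi_1$ contains a finite index subgroup of $\Gamma_H$, which is Zariski dense in $G$.

Suppose that $\Pi_1$ normalises $G$.
By Lemma \ref{grouplemma}, it lies in $G$.
The elements of $R^G$ are then flat on $W^\circ$ and are Hodge classes at $w_0$.
By the theorem of the fixed part \cite[\S4.1]{DeligneII}, they are Hodge classes everywhere.
So the first projection maps $W^\circ$ dominantly to the image of $X$.
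By Lemma \ref{grouplemma}(iii),
\[
\deg X\leq\lambda_1^n\cdot A^{d-n}\cdot W\leq\Delta,
\]
contrary to our assumption.

\smallskip\noindent\textbf{Degenerate points.}
Let $\widetilde W$ be the normalisation of $W$, and let $(E,\varphi)$ be a test pair.
A point of $\widetilde W$ over $E$ has arbitrarily small neighbourhoods that meet $W^\circ$ in a connected set.
Call the point \emph{degenerate} if the restriction of $\varphi$ to such a set extends to a flat isomorphism on all of $W^\circ$.
The degenerate points form an open and closed subset of the preimage of $E$.

If $E=E_I$, there are no degenerate points, because a non-trivial unipotent element cannot centralise $G$, by Lemma \ref{grouplemma}(i).
If $E=E_0$, no degenerate point lies over $\ac\times\ac$.
Indeed, the flat isomorphism would extend to a resolution of the part of $\widetilde W$ over $\ac\times\ac$, and would be the identity above the point in question.
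By the theorem of the fixed part, it would preserve the Hodge structures everywhere.
It also preserves the polarisations and level structures, so $W^\circ$ would lie in the diagonal, which it does not.

\smallskip\noindent\textbf{The level cover.}
Let $\tau$ be $t$ times the number of test pairs, and put $\eta=d^{-1}(1+\tau)^{-d}$.
We apply Proposition \ref{orbitprop} to each matrix of Lemma \ref{complexitylemma}(ii) that arises arbitrarily near a non-degenerate point.
For $E_0$ we use the group $\Pi$.
For $E_I$ we use the diagonal copy of $\Pi_1$.
In both cases, non-degeneracy is condition (iii).
At most $(\Delta t)^{\kappa}$ primes are excluded in total, so there is a prime $q\leq(\Delta t)^{\kappa}$ that is not excluded.

The orbit $\Omega_q$ of $(r,r)$ under $\Pi$ defines a connected \'etale cover of $W^\circ$ of degree $\mu=|\Omega_q|\leq q^{\kappa}$.
This cover carries a tautological pair $(x,y)$ of tuples of flat tensors modulo $q$.
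Let $\pi:Y\to W$ be the normalisation of $W$ in this cover.
Near a point of $\pi^{-1}(E)$, consider the relation
\begin{equation}\label{relation}
\varphi x=y\quad\text{if }E=E_0,\qquad\qquad\varphi x=x\quad\text{if }E=E_I .
\end{equation}
As $Y$ is normal and both sides are flat, the points of $\pi^{-1}(E)$ near which \eqref{relation} holds form an open and closed subset.
Let $E'$ be the part of $\pi^*E$ where \eqref{relation} holds and the point of $\widetilde W$ below is non-degenerate.

By the choice of $q$, fewer than $\eta\mu$ sheets satisfy \eqref{relation} over a point of $W^\circ$ close to a non-degenerate point.
Hence $\pi_*E'\leq\eta\mu\,E|_W$.
Lemma \ref{divisorlemma} now gives a divisor $Z$ for each test pair, and we add all the images $\pi(Z)$ to $W'$.
The degree of $W'$ is at most $(\Delta t)^{\kappa}$.

\smallskip\noindent\textbf{The count.}
The tuple $r$ is flat on $X$.
So $(r,r)$ defines a lift of $S^\circ$ to $Y$, and hence a morphism $C\to Y$.
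Its image lies in none of the divisors $Z$ or $E'$.

At a coincidence, $C$ meets $E_0$ over $\ac\times\ac$.
Nearby, $\varphi$ is parallel transport along a short path in $X$, so it preserves $r$.
Thus the point maps to $E'$.

At a cusp of $x_1$, the first coordinate of $C$ meets the boundary of $\overline\ac$, since $X\to\ac$ is finite.
Let $a_i>0$, for $i\in I$, be its orders of contact with the $\partial_i$.
The local monodromy of $\hc_1$ is $\prod T_i^{a_i}$, and it fixes $r$.
So if $\sum a_i\leq t$, the point maps to the divisor $E'$ of the corresponding test pair.

By Lemma \ref{divisorlemma} and the choice of $\tau$, these two kinds of point number at most $2A\cdot C/t$ in total.
The cusps with $\sum a_i>t$ number at most $\sum_iE_{\{i\}}\cdot C/t\leq A\cdot C/t$.
\end{proof}

\begin{proposition}\label{countprop}
There is a constant $\kappa_0$, depending only on $n$, such that the following hold whenever $t\geq2$ and $\deg X>t^{\kappa_0}$.
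\begin{enumerate}[(i)]
\item There is a dense Zariski open subset of $X$ such that every curve $x:C\dashrightarrow X$ meeting it has at most $(\deg x)/t$ cusps.
\item Let $S\subset X\times X$ be a closed subvariety, other than the diagonal, that dominates the first factor.
There is a dense Zariski open subset of $S$ such that every curve $(x_1,x_2):C\dashrightarrow S$ meeting it has at most $(\deg x_1+\deg x_2)/t$ coincidences.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), we take $S=X\times\{\text{point}\}$.
In (ii), suppose first that $S$ maps into the diagonal of $\ac\times\ac$.
As $X\to\ac$ is unramified, the diagonal is open and closed in $X\times_\ac X$.
So $S$ is disjoint from the diagonal, and there is nothing to prove.
In both cases, we may therefore assume that the image of $S$ meets $\uc$.

Apply Lemma \ref{steplemma} with $W=\pc$.
If $\overline S\subset W'$, replace $W$ by a component of $W'$ containing $\overline S$, and repeat.
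The dimension drops at each step, so all the degrees that occur are at most $t^{\kappa}$, and the lemma continues to apply.
Eventually $\overline S\not\subset W'$, and the bound of the lemma holds for all curves meeting a dense open subset of $S$.
We conclude by \eqref{Acompare}, having run the argument with an integer of size $\kappa t$ in place of $t$.
\end{proof}

\section{Conformal correspondences}\label{confsec}
Let $B=\fc_M(\Gamma_M)$ be as in \S\ref{conformalsub}, and let $T\subset B\times X$ be a correspondence of degree $k$.
Let $\pi:\overline T\to\overline B$ be the normalisation of $\overline B$ in $\CC(T)$.
Let $f:\overline T\dashrightarrow\overline X$ be the induced map to a smooth toroidal compactification of $X$.
It is defined outside a subset of codimension two.

\begin{proposition}\label{confprop}
There is a constant $\kappa_1$, depending only on $n$, such that if $\deg X>(2k)^{\kappa_1}$ then $f^*q_X$ is proportional to $\pi^*q_B$ at the general point of $T$.
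\end{proposition}
\begin{proof}
Call a prime divisor $Z\subset\overline T$ \emph{bad} if it does not lie over $\partial B$, and either $f(Z)\subset\partial X$ or the ramification index $e_Z$ of $\pi$ along $Z$ exceeds $1$.

Let $C_0$ be the intersection of $m-1$ general members of a very ample multiple of $\lc_B$ on the Baily--Borel compactification.
As $m\geq3$, this is a complete curve in $B$.
By Bertini's theorem, $C=\pi^{-1}(C_0)$ is smooth and irreducible, avoids any given subset of codimension two, and is transverse to the bad divisors.
Put $x=f|_C$.
As $f$ is dominant, $\deg x>0$.

\smallskip\noindent\textbf{An upper bound.}
Suppose $t\geq2$ and $\deg X>t^{\kappa_0}$.
By Proposition \ref{countprop}(i), $x$ has at most $(\deg x)/t$ cusps.
Any other point $P\in C$ on a bad divisor is a ramification point of $C\to C_0$.
So $(P,P)$ lies on a component of $C\times_{C_0}C$ other than the diagonal, and it gives a coincidence on the normalisation of that component.

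Each such curve lies in a non-diagonal component of $\overline T\times_{\overline B}\overline T$ that dominates $\overline B$.
The closure $S$ of the image of this component in $X\times X$ dominates the first factor.
It is not the diagonal, because distinct points of $T$ over the same point of $B$ have distinct images in $X$.
As $C_0$ is general, Proposition \ref{countprop}(ii) applies to all of these curves.
Together they have degree $k-1$ over each factor $C$, so they have at most $2(k-1)(\deg x)/t$ coincidences.
As $e_Z\leq k$, we obtain
\[
\sum_{Z\text{ bad}}e_Z\,Z\cdot C\leq\frac{2k^2}{t}\deg x\leq\frac{\kappa k^2}{t}\,f^*\lc_X\cdot C .
\]
If $\kappa_1$ is large enough, we may choose $t>\kappa k^2$.
Then
\begin{equation}\label{fewbad}
\sum_{Z\text{ bad}}e_Z\,Z\cdot C<f^*\lc_X\cdot C .
\end{equation}

\smallskip\noindent\textbf{A lower bound.}
We regard $f^*q_X$ as a rational section of
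\[
\pi^*\opn{Sym}^2\Omega^1_{\overline B}(\log\partial B)\otimes f^*\lc_X^{-2}.
\]
Its poles lie on bad divisors or over $\partial B$.
At a general point of a bad divisor $Z$, choose coordinates with $Z=\{z_1=0\}$ and $\pi(z)=(z_1^{e_Z},z_2,\ldots,z_m)$.
The pull-back of a logarithmic form on $\overline X$ is a combination of
\[
\frac{dz_1}{z_1}=\frac{d(z_1^{e_Z})}{e_Zz_1^{e_Z}},\quad dz_2,\ \ldots,\ dz_m .
\]
So the pole of $f^*q_X$ along $Z$ has order at most $2e_Z$.

Suppose $f^*q_X$ does not vanish identically on $Q\times_{\overline B}\overline T$.
Then it defines an effective Weil divisor on this normal variety, in the class
\[
2\xi+2p^*\Big(\sum_{Z\text{ bad}}e_ZZ-f^*\lc_X+Z_\infty\Big),
\]
where $Z_\infty$ is supported over $\partial B$.
Push this divisor forward to $Q$ and intersect it with $\xi^{2m-3}$.
The result is non-negative, as $\xi$ is nef.
By Lemma \ref{moklemma}, neither $2\xi$ nor $Z_\infty$ contributes, and we obtain
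\[
\Big(\sum_{Z\text{ bad}}e_ZZ-f^*\lc_X\Big)\cdot C\geq0 .
\]
This contradicts \eqref{fewbad}.
Therefore $f^*q_X$ vanishes on the isotropic cone of $q_B$, and the two forms are proportional.
\end{proof}

\begin{proposition}\label{heckeprop}
If $f^*q_X$ is proportional to $\pi^*q_B$, then $m=n$ and $T$ is a Hecke correspondence.
\end{proposition}
\begin{proof}
As $f$ is dominant, $f^*q_X$ has rank $n$ at a general point.
As $q_B$ is non-degenerate, $m=n$.
A general local branch of $T$ therefore lifts to a biholomorphism between open subsets of $\dc_M$ and $\dc_L$ that preserves isotropic tangent vectors.
As $n\geq3$, the holomorphic Liouville theorem \cite{KO} shows that this map is induced by a linear similarity $g:M\otimes\CC\to L\otimes\CC$.

Let $T^\circ\subset T$ be a smooth Zariski open subset.
By analytic continuation, the lifts of the two projections to its universal cover satisfy $z_2=gz_1$.
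So every monodromy pair $(\gamma_1,\gamma_2)\in\Gamma_M\times\rho(\Gamma_H)$ satisfies $\gamma_2g=\pm g\gamma_1$.
The sign is positive on a subgroup of index at most two.
On this subgroup, $\gamma_1$ ranges over a finite index subgroup of $\Gamma_M$, which acts irreducibly on $M\otimes\CC$.
By Schur's lemma, the rational linear equations $\gamma_2g=g\gamma_1$ determine $g$ up to a scalar.
Hence a multiple of $g$ is rational.
It maps $\dc_M$ onto $\dc_L$, and $T$ is the image of its graph.
\end{proof}

\section{Rigidity results}\label{mainsec}
\subsection{Correspondences and rational maps}
\begin{thm}\label{corrthm}
For each $n\geq3$ there are constants $c,\alpha>0$ with the following property.
Let $L$ be a primitive lattice of signature $(2,n)$, let $M$ be any lattice of signature $(2,m)$ with $m\geq3$, and let $\Gamma\subset\Or^+(L)$ and $\Gamma_M\subset\Or^+(M)$ have finite index.
Then every correspondence from $\fc_M(\Gamma_M)$ to $\fc_L(\Gamma)$ of degree
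\[
k\leq c\,|\det L|^{\alpha}
\]
is a Hecke correspondence.
In particular, if one exists then $m=n$, and $M\otimes\QQ$ is similar to $L\otimes\QQ$.
\end{thm}
\begin{proof}
Lift a general local branch of the correspondence to a germ of a map $\dc_M\to\dc_L$.
It suffices to show that this germ is a rational similarity.
Replace $\Gamma_M$ by a neat subgroup of finite index.
Then replace $\Gamma$ successively by $\Or^+(L)$, by $\Or^+(L)\cap\rho(\Gamma_H)$ and by $\rho(\Gamma_H)$, keeping at each stage the component that contains the germ.
By Proposition \ref{volprop}, we obtain a correspondence from $B$ to $X$ of degree $k'\leq\kappa^{\nu}k$, and
\[
\deg X\geq\kappa^{-\nu}|\det L|^{1/(2N^2)} .
\]
We have $\kappa^{\nu}=O(|\det L|^{\varepsilon})$ for every $\varepsilon>0$.
So $\deg X>(2k')^{\kappa_1}$ if $c$ and $\alpha$ are small enough.
The result follows from Propositions \ref{confprop} and \ref{heckeprop}.
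\end{proof}

\begin{thm}\label{mapthm}
Let $L$ be a primitive lattice of signature $(2,n)$ with $n\geq3$, let $\Gamma\subset\Or^+(L)$ have finite index, and let $Y$ be any variety of dimension $n$.
Then every dominant rational map $\fc_L(\Gamma)\dashrightarrow Y$ of degree at most $c|\det L|^{\alpha}$ is modular.
\end{thm}
\begin{proof}
Let $f$ be such a map, let $k$ be its degree, and let $\widetilde f$ be its lift to a meromorphic map on $\dc_L$.
Let $\Gamma'\supset\Gamma$ be the group of rational similarities $g$ of $\dc_L$ such that $\widetilde f\circ g=\widetilde f$.

Choose a very general $z\in\dc_L$.
No non-trivial rational similarity fixes $z$, so $g\mapsto gz$ embeds the coset space $\Gamma\backslash\Gamma'$ in the fibre of $f$ through $z$.
The components of $\fc_L(\Gamma)\times_Y\fc_L(\Gamma)$ that dominate $Y$ are correspondences of degree at most $k$.
By Theorem \ref{corrthm}, each is the image of the graph of a rational similarity, which necessarily belongs to $\Gamma'$.
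Hence the embedding is a bijection, and $|\Gamma':\Gamma|=k$.

It follows that $\Gamma'$ is arithmetic.
The fields $\CC(Y)\subset\CC(\fc_L(\Gamma'))$ both have index $k$ in $\CC(\fc_L(\Gamma))$, so they are equal.
\end{proof}

\subsection{Moduli of hyperk\"ahler manifolds}
We now determine the groups $\Gamma'$ that can occur for moduli spaces.
We write $U$ for the hyperbolic plane, and we use a tilde for the subgroup acting trivially on $L^{\vee}/L$.

\begin{lemma}\label{overlemma}
Let $L=2U\oplus L_0$ be an even lattice of signature $(2,n)$ such that $L^{\vee}/L$ is generated by fewer than $N/2$ elements.
Then every arithmetic group $\Gamma'\supset\widetilde{\SO}^+(L)$ is contained in $\Or^+(L')$ for some $\ZZ$-module $L'$ with $L\subset L'\subset L^{\vee}$.
\end{lemma}
\begin{proof}
We first show that every $\ZZ$-lattice $L'\subset V$ of full rank that is stable under $\widetilde{\SO}^+(L)$ has a rational multiple between $L$ and $L^{\vee}$.
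Scale $L'$ so that it lies in $L^{\vee}$ and contains a primitive vector $x$ of $L^{\vee}$.
Let $e_i,f_i$ be standard bases of the two copies of $U$.
By the Eichler criterion \cite[Proposition 3.3]{GHS2}, we may assume that $x=x_0+ae_1+f_1$ with $x_0\in L_0^{\vee}$ and $a\in\ZZ$.
The transvection $v\mapsto v-(e_2,v)e_1+(e_1,v)e_2$ sends $x$ to $x+e_2$, so $e_2\in L'$.
The orbit of $e_2$ consists of all isotropic vectors of divisor $1$, and these span $L$.
Hence $L\subset L'$.

The isometries in $\Gamma'$ form a normal arithmetic subgroup, which preserves some $L'$ between $L$ and $L^{\vee}$.
Let $g$ be a similarity with multiplier $\mu$ that represents an element of $\Gamma'$.
Then $gL'$ is also stable, so $gL'=bL''$ with $b\in\QQ^*$ and $L\subset L''\subset L^{\vee}$.
At each prime, both $L'$ and $L''$ have a unimodular Jordan component of rank greater than $N/2$.
So the positive number $\mu/b^2$ is a unit at every prime, and $g/b$ is an isometry.
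\end{proof}

Let $\mc$ be a component of a moduli space of primitively polarised K3 surfaces, or of primitively polarised hyperk\"ahler manifolds of $\mathrm{K3}^{[r]}$, generalised Kummer, OG6 or OG10 type.
Let $L$ be the orthogonal complement of the polarisation in the Beauville--Bogomolov lattice $\Lambda$.
If the polarisation has degree $2d$ and divisor $\gamma$, then $|\det L|=2d\,|\det\Lambda|/\gamma^2$.
Let $\delta$ be the product of the primes that divide $\det L$ exactly once.

\begin{cor}\label{hkcor}
\begin{enumerate}[(i)]
\item Every generically finite dominant rational map from $\mc$ of degree at most $c|\det L|^{\alpha}$ is modular.
\item Let $\mc\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_j$ be a sequence of generically finite dominant rational maps, each of degree at most $c\delta^{\alpha}$.
Then the composite is modular, whatever the length $j$.
If $c\delta^{\alpha}\geq2$, then $Y_j$ is not rational.
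\end{enumerate}
\end{cor}
\begin{proof}
By the Torelli theorem and the computation of the monodromy groups \cite{Markman,Mongardi,MR,Onorati}, $\mc$ is birational to $\fc_L(\Gamma)$ for a group with $\widetilde{\SO}^+(L)\subset\Gamma\subset\Or^+(L)$.
As $\Lambda$ contains $3U$, the Eichler criterion shows that $L$ contains $2U$.
So $L$ is primitive, and (i) follows from Theorem \ref{mapthm}.

For the five types in the order listed, $L$ has rank $21,22,6,7,23$, and $L^{\vee}/L$ needs at most $1,2,2,3,2$ generators.
So Lemma \ref{overlemma} applies.
If $L\subset L'\subset L^{\vee}$ and $p\mid\delta$, then $\opn{ord}_p(\det L')=\pm1$.
Hence the primitive rescaling of $L'$ has determinant divisible by $\delta$.
Theorem \ref{mapthm} therefore applies, with the bound $c\delta^{\alpha}$, to every arithmetic group containing $\Gamma$.
The first claim of (ii) follows by induction on $j$.

If $c\delta^{\alpha}\geq2$, the same theorem shows that $\CC(Y_j)$ has only countably many subfields of index two containing $\CC$.
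A rational function field has uncountably many.
\end{proof}

\begin{cor}\label{k3cor}
Let $\fc_{2d}$ be the moduli space of polarised K3 surfaces of degree $2d$, where $2d>2$ is square-free.
Then every generically finite dominant rational map from $\fc_{2d}$ of degree at most $cd^{\alpha}$ is birational to the quotient by a subgroup of the elementary abelian $2$-group $\Or^+(L)/\pm\widetilde{\Or}^+(L)$.
If $d$ is prime, then every such map is birational.
\end{cor}
\begin{proof}
Here $L=2U\oplus2E_8\oplus\langle-2d\rangle$, with $E_8$ negative definite, and $\Gamma=\widetilde{\Or}^+(L)$.
If $L\subset L'\subset L^{\vee}$, then $L'$ agrees with $L$ or with $L^{\vee}$ at each prime.
Hence $\Or^+(L')=\Or^+(L)$.
The first claim follows from Theorem \ref{mapthm} and Lemma \ref{overlemma}.
If $d$ is prime, then the only isometries of $L^{\vee}/L$ are $\pm1$, so the group is trivial.
\end{proof}

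The orbits of this $2$-group on very general K3 surfaces are the sets of Fourier--Mukai partners \cite{Oguiso}.
So a map of small degree from $\fc_{2d}$ can identify a very general K3 surface only with surfaces that are derived equivalent to it.

\end{document}
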